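# The graded quotients of the Abbes–Saito ramification filtrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a henselian discrete valuation field with arbitrary residue field of characteristic $p>0$. Saito embedded the character groups of the graded quotients of the logarithmic and non-logarithmic ramification filtrations of $G_K$ into spaces of twisted differential forms. We prove that both embeddings are isomorphisms, at every rational index in the wild range. We deduce an exact sequence relating the two filtrations. We also prove that Swan conductors are integers, including the case of mixed characteristic $(0,2)$ left open by Xiao.

## 1. Introduction

Let $K$ be a henselian discrete valuation field with uniformizer $\pi$ and residue field $F$ of characteristic $p>0$. Let $\bar K$ be a separable closure, with residue field $\bar F$ and valuation $v$ normalized by $v(\pi)=1$. All indices of filtrations below are rational. Put
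$$\mathfrak m^{(r)}=\{x\in\bar K: v(x)\ge r\}/\{x\in \bar K: v(x)>r\}.$$

Abbes and Saito [AS1] defined two filtrations $G_K^r$ and $G^r_{K,\log}$ of $G_K=\mathrm{Gal}(\bar K/K)$. We write
$$\mathrm{Gr}^r=G_K^r/G_K^{r+},\qquad \mathrm{Gr}^r_{\log}=G^r_{K,\log}/G^{r+}_{K,\log},$$
and $\Xi^r$, $\Xi^r_{\log}$ for their groups of continuous $\mathbb F_p$-valued characters.

Fix a set $\mathcal B\subset\mathcal O_K$ lifting a $p$-basis of $F$. Two cotangent spaces occur.

* The $F$-vector space $\Omega_F(\log)$ has basis $d\log\pi$ and $du$ for $u\in\mathcal B$. The residue map $\mathrm{res}$ takes the coefficient of $d\log\pi$.
* The $\bar F$-vector space $H_K=H_1(L_{\bar F/\mathcal O_K})$, where $L$ is the cotangent complex, has basis $\tilde d\pi$ and $\tilde du$ for $u\in\mathcal B$ [S3, §1.1]. The projection $\mathrm{pr}:H_K\to\Omega^1_F\otimes\bar F$ sends $\tilde du$ to $du$ and $\tilde d\pi$ to $0$.

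### Known results

The groups $\mathrm{Gr}^r_{\log}$, for $r>0$, are abelian [AS2]. They are killed by $p$, by work of Saito [S1, S2] and of Xiao [X1, X2]. For $K$ complete and $F$ finitely generated over a perfect field, Saito constructed an injection
$$\mathrm{rsw}:\Xi^r_{\log}\hookrightarrow\Omega_F(\log)\otimes_F\mathfrak m^{(-r)}\qquad(r>0).\tag{1}$$
This is done in [S1] in equal characteristic, and it is the main theorem of [S2] in mixed characteristic. Kato and Saito [KS] treat general residue fields. They show that on abelian characters of $G_K$ one recovers Kato's refined Swan conductor. Such characters account only for integral $r$, and only for forms rational over $F$.

In [S3], Saito proved for every $K$ that $\mathrm{Gr}^r$ is an $\mathbb F_p$-vector space for $r>1$, and constructed an injection
$$\mathrm{ch}:\Xi^r\hookrightarrow H_K\otimes_{\bar F}\mathfrak m^{(-r)}\qquad(r>1).\tag{2}$$

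For perfect $F$, bijectivity is a classical consequence of geometric local class field theory (cf. [AS2]). For imperfect $F$, the images of (1) and (2) have not, to my knowledge, been determined. A related observation of Deligne, reported in [B], is that on a surface every direction occurs in some singular support. It does not prescribe the index or the form.

Xiao [X1, X2] proved that the Swan conductor of a representation is an integer, except in mixed characteristic $(0,2)$. There he obtained $\mathrm{Sw}\in\frac12\mathbb Z$ and left integrality open [X2, §0.1]. Integrality of the non-logarithmic conductor holds in general [S3].

### New results

Section 3 gives a construction of (1) for arbitrary $F$. Section 6 checks that it is the map of [S1, S2], up to the sign convention, whenever the latter is defined.

**Theorem A.** *For every $K$, the map (1) is bijective for all $r>0$, and the map (2) is bijective for all $r>1$. In particular, in the setting of [S2, Theorem 2], the canonical surjection*
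$$\pi_1(\Theta^{(r)}_{\bar F})^{\rm alg}\to \mathrm{Gr}^r_{\log},\qquad \Theta^{(r)}_{\bar F}=\mathrm{Hom}_F(\Omega_F(\log),\mathfrak m^{(r)}),$$
*is an isomorphism.*

Thus each graded quotient is the Pontryagin dual of an explicit vector space.

**Theorem B.** *The inclusions $G_K^{r+1}\subset G^r_{K,\log}\subset G_K^r$ induce exact sequences*
$$\mathrm{Gr}^{r+1}_{\log}\to\mathrm{Gr}^{r+1}\to\mathrm{Gr}^r_{\log}\quad(r>0),\qquad \mathrm{Gr}^{r+1}\to\mathrm{Gr}^r_{\log}\to\mathrm{Gr}^r\quad(r>1).$$
*Under (1) and (2), the restriction $\Xi^r\to\Xi^r_{\log}$ is $\mathrm{pr}$, and the restriction $\Xi^r_{\log}\to\Xi^{r+1}$ is $\omega\mapsto\mathrm{res}(\omega)\,\tilde d\pi/\pi$.*

**Theorem C.** *Let $V$ be a finite-dimensional representation of a finite quotient of $G_K$ over a field of characteristic $\ne p$, or an $\ell$-adic representation with $\ell\neq p$. Then $\mathrm{Sw}_KV\in\mathbb Z$.*

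The new case of Theorem C is mixed characteristic $(0,2)$.

All three theorems come from one explicit family of extensions. Its equations use very high $p$-power powers of the unknowns as coefficients. On a small polydisc around a solution these powers are almost constant, in either characteristic. They supply the fractional valuations and inseparable residues that $K$ lacks, and the system reduces to independent Artin–Schreier equations.

## 2. The results we use

All objects above are unchanged on passing to the completion of $K$ or to an unramified algebraic extension. We assume from now on that $K$ is complete.

Affinoids are taken over a complete algebraically closed field $C\supset\bar K$, and "point" means $C$-point. Connected components and reductions are compatible with enlarging $C$. When we apply this section to an extension of $K$ of ramification index $m$, we keep the valuation $v$. The upper index $mr$ then corresponds to the inequality $v\ge r$.

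### 2.1. The filtrations

We use the following facts from [AS1, §3].

**(F1)** Let $L\subset\bar K$ be finite over $K$. Write $\mathcal O_L=\mathcal O_K[X_1,\dots,X_n]/I$, and let $\beta$ be the image of $X$. If $\sigma\in G_K^r$, then $\beta$ and $\sigma\beta$ lie in the same connected component of $\{x\in\mathcal O_C^n: v(f(x))\ge r\text{ for all }f\in I\}$.

**(F2)** In a finite quotient of $G_K$, both filtrations are left continuous, with finitely many jumps, all rational. For $r>0$ we have $G_K^{r+1}\subset G^r_{K,\log}\subset G^r_K$. If $K'/K$ is tame of ramification index $n$, then $G^{nr}_{K',\log}=G^r_{K,\log}$.

**Lemma 2.1.** *Let $f_1,\dots,f_k\in\mathcal O_K[X_1,\dots,X_n]$ vanish at $\alpha\in\mathcal O_{\bar K}^n$. Let $U^r$ be the connected component of $\alpha$ in $\{x\in\mathcal O_C^n:v(f_j(x))\ge r\text{ for all }j\}$. Then $\sigma\alpha\in U^r$ for every $\sigma\in G_K^r$.*

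*Proof.* Extend $\alpha$ to a system of generators of $\mathcal O_{K(\alpha)}$, apply (F1), and project to the first $n$ coordinates. ∎

### 2.2. The characteristic form

Let $A$ be a smooth $\mathcal O_K$-algebra, and let $\xi:A\to\bar F$ be an $\mathcal O_K$-homomorphism with kernel $\mathfrak n$. The transitivity triangle gives an exact sequence
$$0\to H_K\to H_1(L_{\bar F/A})\to\Omega^1_{A/\mathcal O_K}\otimes_A\bar F .$$
Through $\mathfrak n/\mathfrak n^2$, an element $f\in\mathfrak n$ defines an element of the middle term, with image $\pm df(\xi)$ on the right. Call $f$ *critical* if $df(\xi)=0$. A critical $f$ thus has a class $[f]\in H_K$. By functoriality and [S3, §1.1], these classes have the following properties.

* **(i)** $[f]$ depends only on $f$ modulo $\mathfrak n^2$, and is compatible with morphisms of pairs $(A,\xi)$.
* **(ii)** $[\pi]=\tilde d\pi$. If $u\in\mathcal O_K$, $y\in A$ and $u-y^p\in\mathfrak n$, then $[u-y^p]=\tilde du$. This is the definition of $\tilde du$.
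* **(iii)** $\mathrm{pr}[f]$ is the absolute differential at $\xi$ of $f\bmod\pi$. For a polynomial $f=\sum a_JX^J$ it equals $\sum\xi(X)^J\,d\bar a_J$.
* **(iv)** If $\xi$ factors through a map $A\to\mathcal O_M$ killing $f$, with $M/K$ finite, then $[f]$ maps to $0$ in $H_M$.

We recall the construction of (2) from [S3, §§3–4], in the language of affinoids.

**(F3)** Let $r>1$, and let $M/K$ be finite Galois with group $G$ and $G^{r+}=1$. Write $\mathcal O_M=A/I$, with $A$ smooth over $\mathcal O_K$ and every element of $I$ critical (a minimal immersion). Let $\iota:A\to\mathcal O_M\subset\mathcal O_C$ be the tautological point. Let $D$ be its connected component in the affinoid of $\mathcal O_C$-points of $A$ at which $v(g)\geq r$ for all $g\in I$.

The functions $g/c$, for $g\in I$ and $v(c)=r$, map the reduction $\bar D$ to the affine space whose linear forms are $(I\otimes_A\bar F)\otimes\mathfrak m^{(-r)}$. This map is a connected étale $G^r$-torsor, and $\sigma\in G^r$ carries the reduction of $\iota$ to that of $\sigma\iota$. The push-out of the torsor by a character $\chi:G^r\to\mathbb F_p$ is the covering $T^p-T=\ell$ for a unique linear form $\ell=\sum g_j/c_j$. One has
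$$\mathrm{ch}(\chi)=\sum[g_j]/c_j.$$
This is independent of the choices and defines the injective homomorphism (2).

**Lemma 2.2.** *In Lemma 2.1, suppose that $r>1$ and that $G_K^{r+}$ fixes $\alpha$. Let $f$ be one of the $f_j$, critical at $\bar\alpha$, and let $c\in\bar K$ have valuation $r$. Suppose that $\tau\in\bar K[X]$ satisfies*
$$\tau(\alpha)=0,\qquad v(\tau^p-\tau-f/c)>0\ \text{ on }U^r.$$
*Then $\chi(\sigma)=\overline{\tau(\sigma\alpha)}$ defines an element of $\Xi^r$, and $\mathrm{ch}(\chi)=[f]/c$.*

*Proof.* The Galois closure $M$ of $K(\alpha)$ has $G^{r+}=1$. Take $A,I,D$ as in (F3), and lift the coordinates of $\alpha$ to $A$. The resulting map $\mathcal O_K[X]\to A$ sends each $f_j$ into $I$, so it maps $D$ into $U^r$.

The pull-back of $\tau$ to $D$ is integral. Its reduction satisfies $\bar\tau^p-\bar\tau=\ell$, where $\ell$ is the linear form defined by $f/c$. Since $\bar D$ is connected, $\sigma^*\bar\tau-\bar\tau$ is a constant in $\mathbb F_p$ for each $\sigma\in G^r$. Evaluating at $\iota$ shows that this constant is $\chi(\sigma)$. So $\chi$ is a character, and $\bar\tau$ identifies the push-out by $\chi$ with $T^p-T=\ell$. The formula follows from (F3) and (i). ∎

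### 2.3. The non-logarithmic conductor

Let $V$ be a representation of a finite quotient of $G_K$ over a field of characteristic $\ne p$. For $s>1$, let $V_{(s)}$ be the largest summand on which $G_K^{s+}$ acts trivially and $G^s_K$ has no invariants. Define $V^{(r)}$, for $r>0$, in the same way from the logarithmic filtration. Put
$$\mathrm{dt}_KV=\sum_{s>1}s\dim V_{(s)},\qquad \mathrm{Sw}_KV=\sum_{r>0}r\dim V^{(r)}.$$

**(F4)** $\mathrm{dt}_KV$ is an integer [S3].

Indeed, $K$ has an extension with perfect residue field that preserves the groups $G^s$, $s>1$, in finite quotients [S4, §2]. Over that extension, $\mathrm{dt}$ is the classical Swan conductor plus $\sum_{s>1}\dim V_{(s)}$.

## 3. The logarithmic map for arbitrary residue fields

From now on, except in §6, we assume that $F$ is separably closed. The auxiliary fields used here are those of [KS, §4].

For $p\mid m$, let $K_m$ be the completion of $K(t)$ for the Gauss valuation with $v(t)=1/m$. Then $t=t_m$ is a uniformizer, $w=\pi/t^m$ is a unit, and the residue field is $F(w)$. Embed $K_m$ in $K_{mm'}$ by $t_m=t_{mm'}^{m'}$. Let $C$ be the completed algebraic closure of $\bigcup_m K_m$. Its residue field $\kappa$ is an algebraic closure of $F(w)$. We identify
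$$\Omega_F(\log)\otimes_FF(w)=\Omega^1_{F(w)},\qquad du\mapsto du,\quad d\log\pi\mapsto d\log w.\tag{3}$$

Let $M/K$ be finite separable, with residue field $E$, uniformizer $\pi_M$, and ramification index $e_M$ dividing $m$. The residue $z$ of $\pi_M/t^{m/e_M}$ satisfies $z^{e_M}\in E^\times w$. Hence $[E(z):F(w)]=[M:K]$. It follows that $MK_m/K_m$ has degree $[M:K]$ and ramification index $1$. Using the inclusions $K_m\subset K_{mm'}$, we see that every $K_m$ is linearly disjoint from $\bar K$ over $K$.

**(F5)** [KS, 4.2] If $M/K$ is Galois with group $G$ and $pe_M\mid m$, then $G^r_{\log}=\mathrm{Gal}(MK_m/K_m)^{mr}$ for all $r>0$.

Let $\chi\in\Xi^r_{\log}$. Choose $M$ such that $G^{r+}_{\log}=1$ and $\chi$ factors through $G^r_{\log}$. Choose $m$ with $pe_M\mid m$ and $mr>1$. By (F5), $\chi$ defines a character $\chi_m$ of $G_{K_m}^{mr}/G_{K_m}^{mr+}$. Using (3), put
$$\mathrm{rsw}(\chi)=\mathrm{pr}(\mathrm{ch}(\chi_m))\in\bigl(\Omega_F(\log)\otimes_F\mathfrak m^{(-r)}\bigr)\otimes_{\bar F}\kappa .$$

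**Proposition 3.1.** *This defines an injective homomorphism (1), independent of $M$ and $m$. It is unchanged on replacing $K$ by $K'=K(\pi')$, where $\pi'^n=\pi$ and $p\nmid n$, under the identification $d\log\pi=n\,d\log\pi'$.*

*Proof.* *Independence.* If $m\mid m'$, then $\mathcal O_{MK_{m'}}=\mathcal O_{MK_m}\otimes_{\mathcal O_{K_m}}\mathcal O_{K_{m'}}$, because the right side modulo $t_{m'}$ is a field. A minimal immersion therefore base changes to a minimal immersion, with the same closed fibre, the same affinoid $D$ and the same torsor. By (iii), $\mathrm{pr}(\mathrm{ch}(\chi_m))$ does not change. For $m$ sufficiently divisible, enlarging $M$ does not change $\chi_m$. So $\mathrm{rsw}$ is well defined and additive.

*Injectivity.* By (iv), $\mathrm{ch}(\chi_m)$ is killed by $H_{K_m}\to H_{MK_m}$. The kernel of $\mathrm{pr}$ is spanned by $\tilde dt$, which is not killed, since $t$ is a uniformizer of $MK_m$. So $\mathrm{rsw}(\chi)=0$ forces $\mathrm{ch}(\chi_m)=0$, and hence $\chi=0$.

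*The coefficients lie in $\bar F$.* For $a\in\mathcal O_K^\times$, the substitution $t\mapsto at$ is an automorphism of $K_m$. It fixes $d\log w$, because $p\mid m$. By linear disjointness it extends to automorphisms of the separable closure of $K_m$ that fix $\bar K$. Each such extension preserves $\chi_m$, and so fixes the coefficients in $\kappa$ of $\mathrm{rsw}(\chi)$.

The residue field of $\bar KK_m$ is $\bar F(y)$, where $y$ is the residue of $t/\gamma$ for some $\gamma\in\bar K$ with $v(\gamma)=1/m$. The extensions with $a=1$ induce all automorphisms of $\kappa/\bar F(y)$. So some $p^j$-th power of each coefficient lies in $\bar F(y)$. This rational function is invariant under $y\mapsto\bar ay$ for all $\bar a$ in the infinite group $F^\times$. It is therefore constant.

*Tame extensions.* The field $K'_m=K_{mn}(\pi')=K_{mn}(w^{1/n})$ is unramified over $K_{mn}$, and $d\log w=n\,d\log w^{1/n}$. ∎

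## 4. A family of extensions

Fix the following data: $\delta\in\{0,1\}$, a rational number $r$ with $r+\delta>1$, an element $c\in\bar K$ with $v(c)=r$, and a finite subset of $\mathcal B$. We will use $\delta=0$ for (2) and $\delta=1$ for (1).

Choose an integer $N$ such that
$$N>p,\qquad Nr\in\mathbb Z,\qquad N(r+\delta)-p>N.\tag{4}$$
In particular $Nr>p$. Choose $\varpi\in C$ with $\varpi^N=\pi$.

Since $F$ is separably closed, $\bar F$ is generated over $F$ by the $p$-power roots of the $p$-basis. We can therefore enlarge the given finite set to $\{u_1,\dots,u_d\}\subset\mathcal B$, and find a power $q'$ of $p$ and $\Gamma\in\mathcal O_K[Y_1,\dots,Y_d]$, such that
$$\overline{c/\varpi^{Nr}}=\bar\Gamma(\bar u_1^{1/q'},\dots,\bar u_d^{1/q'}).\tag{5}$$
The case $d=0$ is allowed. Next choose a power $q\ge p$ of $p$ such that, for $x,x'\in\mathcal O_C$,
$$v(x-x')\ge\tfrac1{2N}\ \Longrightarrow\ v(x^q-x'^q)>r+1.\tag{6}$$
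This is possible because $v(x-x')\ge\mu>0$ implies $v(x^p-x'^p)\ge\min(p\mu,\mu+1)$.

Put $e=qN$. In $\mathcal O_K[X_0,\dots,X_d]$ define
$$
\begin{aligned}
h_i&=\Gamma(X_1^q,\dots,X_d^q)\,X_0^{q(Nr-p)}\bigl(X_i^p-X_0^{q(p-1)}X_i\bigr)&&(0\le i\le d),\\
f_0&=\pi-X_0^{e}+\pi^\delta h_0,\\
f_i&=u_i-X_i^{qq'}+h_i&&(1\le i\le d).
\end{aligned}
$$
By (4), every $h_i$ is divisible by $X_0^2$. If $\delta=0$, every $h_i$ is divisible by $X_0^{e+1}$.

The ideal
$$\mathfrak n=(X_0,f_0,\dots,f_d)=(X_0,\ \pi,\ u_1-X_1^{qq'},\dots,u_d-X_d^{qq'})$$
is maximal, because the $\bar u_i$ are $p$-independent. Its $d+2$ generators form a regular system of parameters. Hence
$$R=\mathcal O_K[X]_{\mathfrak n}/(f_0,\dots,f_d)$$
is a discrete valuation ring with uniformizer $X_0$. The relation $f_0=0$ gives $\pi\in X_0^e(1+X_0R)$. The residue field of $R$ is finite over $F$, so $R$ is the local ring of a finite type $\mathcal O_K$-algebra at a quasi-finite point. As $\mathcal O_K$ is henselian, $R$ is finite over it. Thus $R=\mathcal O_L$ for a finite extension $L/K$ of ramification index $e$.

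Embed $L$ in $C$. Let $\alpha=(\alpha_0,\dots,\alpha_d)$ be the image of $X$, and put $\lambda=\alpha_0^q$, so that $v(\lambda)=1/N$. Since $v(\lambda^N-\pi)>1$, some root $\varpi'$ of $T^N-\pi$ satisfies $v(\lambda-\varpi')>1/N$. This polynomial is irreducible over $K$, so we may choose the embedding so that $\varpi'=\varpi$.

By (5), the element $\Gamma(\alpha_1^q,\dots,\alpha_d^q)\lambda^{Nr}$ then has the same leading term as $c$. Only the class of $c$ in $\mathfrak m^{(r)}$ will matter, so we replace $c$ by this element. Put
$$c_0=\pi^\delta c,\qquad c_i=c\quad(i\ge1),\qquad\tau_i=\frac{X_i-\alpha_i}{\lambda}\quad(0\le i\le d),$$
and let $\Delta$ be the polydisc $\{x: v(x_i-\alpha_i)\ge\frac1{2N}\text{ for all }i\}$.

**Lemma 4.1.** *On $\Delta$ we have $v(\tau_i^p-\tau_i-f_i/c_i)>0$ for $0\le i\le d$.*

*Proof.* Apart from the two displayed terms $X_i^p$ and $X_i$ in $h_i$, the variables enter $f_i$ only through $X_0^q,\dots,X_d^q$. By (6), replacing these by $\alpha_0^q,\dots,\alpha_d^q$ causes an error on $\Delta$ of valuation $>r+1\ge v(c_i)$. Subtracting $f_i(\alpha)=0$, we obtain
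$$f_i/c_i\equiv\lambda^{-p}\bigl(X_i^p-\alpha_i^p-\lambda^{p-1}(X_i-\alpha_i)\bigr)$$
modulo elements of positive valuation. Finally, $X_i^p-\alpha_i^p\equiv(X_i-\alpha_i)^p$ modulo $p$, and $v(p\lambda^{-p})\ge1-p/N>0$. ∎

**Lemma 4.2.**

*(a) The extension $L/K$ is separable. The point $\alpha$ is the only common zero of the $f_i$ at which every $\tau_i$ has positive valuation.*

*(b) Let $U$ be a connected affinoid with a morphism to the unit polydisc whose image contains $\alpha$. Suppose that $v(f_i/c_i)\ge-\frac1{2N}$ on $U$ for all $i$. Then $U$ maps into $\Delta$. If moreover $v(f_j/c_j)>0$ on $U$ for some $j$, then $v(\tau_j)>0$ on $U$.*

*Proof.* (a) Use $T_i=\tau_i$ as coordinates. The unit polydisc in these coordinates lies in $\Delta$. By Lemma 4.1,
$$f_i/c_i=T_i^p-T_i+E_i(T),$$
where $E_i(0)=0$ and all coefficients of $E_i$ have positive valuation. The Jacobian at $T=0$ is invertible, so $L=K(\alpha)$ is separable. Suppose that $T\ne0$ and all $v(T_j)>0$. For an index $i$ minimizing $v(T_i)$ we get $v(f_i/c_i)=v(T_i)<\infty$, so $T$ is not a common zero.

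(b) Consider a point of $U$ mapping into $\Delta$. Lemma 4.1 gives $v(\tau_i^p-\tau_i)\ge-\frac1{2N}$, so $v(\tau_i)\ge-\frac1{2pN}$. Hence $v(X_i-\alpha_i)\ge\frac3{4N}$ for all $i$ at that point.

The preimage of $\Delta$ and the sets $\{v(X_i-\alpha_i)\le\frac1{2N}\}$, for $0\le i\le d$, form a finite affinoid covering of $U$. We have just shown that the first set is disjoint from all the others. It is non-empty and $U$ is connected, so it equals $U$.

If $v(f_j/c_j)>0$ on $U$, then $v(\tau_j^p-\tau_j)>0$ on $U$. So $U$ is the disjoint union of the affinoid subdomains $\{v(\tau_j)=0\}$ and $\{v(\tau_j^{p-1}-1)=0\}$. The second contains a preimage of $\alpha$, so it equals $U$. On it we have $v(\tau_j)>0$. ∎

## 5. Proofs of Theorems A and B

For $\sigma\in G_K$ with $\tau_i(\sigma\alpha)$ integral, put $\chi_i(\sigma)=\overline{\tau_i(\sigma\alpha)}$.

**Proposition 5.1.** *The point $\alpha$ is fixed by $G_K^{(r+\delta)+}$ and by $G_{K,\log}^{r+}$. Each $\chi_i$ restricts to an element of $\Xi^{r+\delta}$ and to an element of $\Xi^r_{\log}$. Their images under (2) and (1) are as follows, where $1\le i\le d$.*

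| | $\mathrm{ch}(\chi_0)$ | $\mathrm{ch}(\chi_i)$ | $\mathrm{rsw}(\chi_0)$ | $\mathrm{rsw}(\chi_i)$ |
|---|---|---|---|---|
| $\delta=0$ | $\tilde d\pi/c$ | $\tilde du_i/c$ | $0$ | $du_i/c$ |
| $\delta=1$ | $\tilde d\pi/(\pi c)$ | $0$ | $d\log\pi/c$ | $du_i/c$ |

*Proof.* *The non-logarithmic filtration.* Put $s=r+\delta$, so that $v(c_i)\le s$ for all $i$. We apply Lemma 2.1 to $f_0,\dots,f_d$.

For $s'>s$, all $f_i/c_i$ have positive valuation on $U^{s'}$. By Lemma 4.2(b), so do all $\tau_i$. By Lemma 4.2(a), $\sigma\alpha=\alpha$ for $\sigma\in G_K^{s'}$. Thus $G_K^{s+}$ fixes $\alpha$.

Lemma 4.2(b) also gives $U^s\subset\Delta$, so the congruences of Lemma 4.1 hold on $U^s$. Modulo $\mathfrak n^2$ we have $f_0\equiv\pi$ and $f_i\equiv u_i-X_i^{qq'}$. These polynomials are therefore critical, with classes $\tilde d\pi$ and $\tilde du_i$, by (i) and (ii).

When $v(c_i)=s$, Lemma 2.2 gives $\mathrm{ch}(\chi_i)=[f_i]/c_i$. In the remaining case, $\delta=1$ and $i\ge1$, we have $v(f_i/c_i)>0$ on $U^s$. Then $\chi_i$ vanishes on $G_K^s$ by Lemma 4.2(b).

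*The logarithmic filtration.* Let $M$ be the Galois closure of $L$, and take $m$ with $pe_M\mid m$ and $mr>1$. Substitute $X_0=t^{m/e}Z$, and put $\varphi_0=f_0/\pi$ and $\varphi_i=f_i$ for $i\geq1$. These polynomials lie in $\mathcal O_{K_m}[Z,X_1,\dots,X_d]$ and vanish at the integral point
$$\alpha'=(\alpha_0/t^{m/e},\alpha_1,\dots,\alpha_d).$$
By the divisibility properties of the $h_i$,
$$\varphi_0\equiv1-w^{-1}Z^e,\qquad\varphi_i\equiv u_i-X_i^{qq'}\pmod t .$$
So they are critical, and (iii) gives $\mathrm{pr}[\varphi_0]=d\log w$ and $\mathrm{pr}[\varphi_i]=du_i$.

Let $r'\ge r$. On the region where all $v(\varphi_i)\ge r'$, we have
$$v(f_0/c_0)\ge r'-r+1-\delta,\qquad v(f_i/c_i)\ge r'-r\quad(i\ge1).$$
Take $r'>r$. Lemma 2.1 over $K_m$ and Lemma 4.2 show, as before, that $G_{K_m}^{mr+}$ fixes $\alpha'$. By (F5), $G^{r+}_{K,\log}$ fixes $\alpha$, and hence fixes $M$.

Now take $r'=r$. The connected component of $\alpha'$ maps into $\Delta$. If $i\ge1$ or $\delta=1$, then $f_i/c_i=\varphi_i/c$. Lemma 2.2 over $K_m$ then gives $\mathrm{rsw}(\chi_i)=\mathrm{pr}[\varphi_i]/c$, which is the stated value by (3). If $i=0$ and $\delta=0$, then $v(f_0/c_0)>0$ on this component, so $\chi_0$ vanishes on $G^r_{K,\log}$. ∎

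**Proof of Theorem A.** The element $c$ and the initial finite subset of $\mathcal B$ were arbitrary. Taking $\delta=0$, the image of (2) contains $\tilde d\pi/c$ and $\tilde du/c$ for all $u\in\mathcal B$ and all $c$ of valuation $r$. Taking $\delta=1$, the image of (1) contains all $d\log\pi/c$ and $du/c$. These elements generate the targets as abelian groups, so both injections are bijective. The assertion about $\pi_1^{\rm alg}$ is proved in §6. ∎

By injectivity, the characters $\chi_i$ with $\delta=0$ generate $\Xi^r$, and those with $\delta=1$ generate $\Xi^r_{\log}$.

**Proof of Theorem B.** The two rows of the table verify the formulas for the two restriction maps on generators. The kernel of $\mathrm{pr}$ is spanned by $\tilde d\pi$, so it is the image of $\omega\mapsto\mathrm{res}(\omega)\tilde d\pi/\pi$. The kernel of the latter map is spanned by the $du$, so it is the image of $\mathrm{pr}$. By Theorem A the sequences of character groups are exact. The graded quotients are profinite abelian groups killed by $p$, so Pontryagin duality finishes the proof. ∎

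## 6. Agreement with Saito's logarithmic map

In this section $K$ is complete and $F$ is finitely generated over a perfect field $k$. Put $W=W(k)$ in mixed characteristic and $W=k$ in equal characteristic. We recall the construction of [AS2, §5] and [S1], in the form given in [S2, §1].

One takes a smooth affine $W$-scheme $P_0$, a smooth divisor $D_0=\{\tilde\pi=0\}$, and a map $s:\mathrm{Spec}\,\mathcal O_K\to P_0$. The element $\pi=s^*\tilde\pi$ must be a uniformizer. At the closed point, $s$ must induce an isomorphism of residue fields and an isomorphism $\Omega^1_{P_0/W}(\log D_0)\otimes F\cong\Omega_F(\log)$.

For a finite separable extension $L/K$, one takes data $(Q_0,E_0)$ of the same kind for $L$, with a finite flat map $Q_0\to P_0$. Its pull-back by $s$ must be $\mathrm{Spec}\,\mathcal O_L$, and $D_0$ must pull back to $e_{L/K}E_0$.

Let $B$ be the affinoid of points $y\in P_0(\mathcal O_C)$ satisfying
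$$v(a(y)-s^*a)\ge r\quad(a\in\mathcal O(P_0)),\qquad v(\tilde\pi(y)/\pi-1)\ge r .$$
Its reduction is $\Theta=\Theta^{(r)}_{\bar F}$. The functions $(a-s^*a)/c$ and $(\tilde\pi/\pi-1)/c$ reduce to the linear forms $da/c$ and $d\log\pi/c$.

If $G^{r+}_{K,\log}$ fixes $L$, the reduction of the preimage of $B$ in $Q_0$ is a finite étale covering of $\Theta$, independent of the choices. Its fibre at $0$ is $\mathrm{Hom}_K(L,\bar K)$. The monodromy on these fibres defines the surjection $\pi_1(\Theta)^{\rm alg}\to\mathrm{Gr}^r_{\log}$. Saito's injection is its dual, where characters of $\pi_1(\Theta)^{\rm alg}$ are identified with linear forms through Artin–Schreier coverings.

**Proposition 6.1.** *Saito's injection equals the map of §3, up to a sign depending only on conventions.*

*Proof.* It suffices to compare the two maps on the generators $\chi_i$ with $\delta=1$. We may take $\{u_1,\dots,u_d\}=\mathcal B$. Put $\omega_0=d\log\pi/c$ and $\omega_i=du_i/c$.

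Only the residues of the coefficients of $\Gamma$ are prescribed. After a finite unramified extension of $K$, and after passing to an étale neighbourhood in $P_0$, we may choose the $u_i$ and the coefficients of $\Gamma$ to be pull-backs of functions on $P_0$. The equations of §4 then lift to polynomials $\tilde f_i$ over $\mathcal O(P_0)$.

Let $Q_0\subset P_0\times\mathbb A^{d+1}$ be their zero locus near $\mathrm{Spec}\,\mathcal O_L$, and let $E_0=\{X_0=0\}$. At the closed point of $\mathrm{Spec}\,\mathcal O_L$, the differentials
$$d\tilde f_0=d\tilde\pi,\qquad d\tilde f_i=d\tilde u_i,\qquad dX_0$$
are linearly independent. So $Q_0$ and $E_0$ are smooth over $W$ there. The function $\tilde\pi$ is a unit times $X_0^e$. The forms $d\log X_0,dX_1,\dots,dX_d$ give a basis of the logarithmic differentials both of $Q_0$ and of the residue field of $L$. The map $Q_0\to P_0$ is quasi-finite between regular schemes of the same dimension, hence flat. It becomes finite after passing to an étale neighbourhood of $s$ and shrinking $Q_0$. Thus $(Q_0,E_0)$ satisfies the required conditions.

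At a point $(y,x)$ of $Q_0$ above $B$, we have $v(x_0)>0$ and $f_i(x)=f_i(x)-\tilde f_i(y,x)$. Since $X_0$ divides $h_i$, this gives
$$f_0(x)/c_0\equiv(1-\tilde\pi(y)/\pi)/c,\qquad f_i(x)/c_i\equiv(u_i-\tilde u_i(y))/c$$
modulo elements of positive valuation. By Lemmas 4.2(b) and 4.1, the equation $\bar\tau_i^p-\bar\tau_i=-\omega_i$ holds on the reduction of the connected component of $(s,\alpha)$.

Consider an element of $\pi_1(\Theta)$ that carries $\alpha$ to $\sigma\alpha$. It acts on the covering $T^p-T=-\omega_i$ by adding $\overline{\tau_i(\sigma\alpha)}=\chi_i(\sigma)$. So Saito's injection sends $\chi_i$ to $\pm\omega_i$, with one sign for all generators. Now compare with Proposition 5.1. ∎

Saito's injection is therefore bijective. By duality, $\pi_1(\Theta)^{\rm alg}\to\mathrm{Gr}^r_{\log}$ is an isomorphism. This completes the proof of Theorem A.

## 7. Integrality of the Swan conductor

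The strategy of comparing the two conductors after a large tame base change is taken from Xiao [X2, §0.2, Step IV]. The generators of §5 let us prove the dichotomy proposed there for every $p$.

**Proposition 7.1.** *Let $r>0$, and let $M/K$ be finite Galois with group $G$ and $G^{r+}_{\log}=1$. For $p\nmid n$, put $K'=K(\pi')$ with $\pi'^n=\pi$, and let $G'^s$ be the image of $G_{K'}^s$ in $G$. For all sufficiently large such $n$, we have $G'^{nr}=G^r_{\log}$ and $G'^{(nr+1)+}=1$, and every character $\chi:G^r_{\log}\to\mathbb F_p$ satisfies the following.*

*(a) If $\mathrm{res}(\mathrm{rsw}\,\chi)\ne0$, then $\chi$ is non-trivial on $G'^{nr+1}$.*

*(b) If $\mathrm{res}(\mathrm{rsw}\,\chi)=0$, then $\chi$ is trivial on $G'^{nr+}$.*

*Proof.* By (F2), we have $G_{\log}^{s/n}\subset G'^s\subset G_{\log}^{(s-1)/n}$ for $s>1$. Together with left continuity, this gives the first two assertions. Part (a) follows from Proposition 3.1 and Theorem B applied to $K'$.

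For (b), there are finitely many characters, so we may treat one at a time. Since the residue vanishes, $\mathrm{rsw}\,\chi$ is a finite sum of terms $du/c$ with $u\in\mathcal B$. So $\chi$ is a finite sum of characters $\chi_i$, with $i\ge1$, from constructions with $\delta=1$. Enlarge $M$ to contain the corresponding fields $L$. This preserves the condition $G_{\log}^{r+}=1$, and it suffices to prove (b) for the larger field. We may thus assume that $\chi=\chi_i$, and we use the notation of §4.

Take $n\ge2N$ with $nr>1$ and $G'^{nr}=G^r_{\log}$. Choose $\beta\in\bar K$ with $\beta^n=\alpha_0$, and put $\gamma=\beta^e/\pi'$. Then $\gamma^n=1+h_0(\alpha)$, so $\gamma$ is a unit. Set $X_0=Z^n$. The polynomials
$$\pi'Y-Z^e,\qquad Y^n-1-h_0,\qquad f_1,\dots,f_d$$
in $\mathcal O_{K'}[Z,Y,X_1,\dots,X_d]$ vanish at $(\beta,\gamma,\alpha_1,\dots,\alpha_d)$. Moreover,
$$f_0=\bigl((\pi'Y)^n-(Z^e)^n\bigr)-\pi(Y^n-1-h_0).$$

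Let $r'>r$, and consider the region where all the listed polynomials have valuation $\ge r'$. There both $\pi'Y$ and $Z^e$ have valuation $\ge1/n$. The identity above then gives $v(f_0)\ge r'+(n-1)/n$. So on this region
$$v(f_0/c_0)>-\tfrac1n\ge-\tfrac1{2N},\qquad v(f_j/c_j)>0\quad(j\ge1).$$
By Lemma 2.1 over $K'$ and Lemma 4.2(b), we have $v(\tau_i(\sigma\alpha))>0$ for all $\sigma\in G_{K'}^{nr'}$. The image of $\sigma$ in $G$ lies in $G^r_{\log}$, and the value of $\chi_i$ on it is $\overline{\tau_i(\sigma\alpha)}=0$. ∎

**Proof of Theorem C.** Reducing a stable lattice of an $\ell$-adic representation modulo the maximal ideal preserves the Swan conductor. So we may assume that $V$ has finite image and that the coefficient field is algebraically closed.

Fix an isomorphism $\mathbb F_p\cong\mu_p$. For $r>0$, the restriction of $V^{(r)}$ to $G^r_{K,\log}$ is a sum of non-trivial characters $\chi\in\Xi^r_{\log}$. Let $\nu(V)$ be the number of these characters, over all $r$ and counted with multiplicity, for which $\mathrm{res}(\mathrm{rsw}\,\chi)\ne0$.

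Apply Proposition 7.1 to each non-zero $V^{(r)}$. For large $n$ prime to $p$, the $\chi$-eigenspace has non-logarithmic slope $nr+1$ over $K(\pi^{1/n})$ in case (a), and slope $nr$ in case (b). Therefore
$$\mathrm{dt}_{K(\pi^{1/n})}V=n\,\mathrm{Sw}_KV+\nu(V).$$
By (F4), $n\,\mathrm{Sw}_KV$ is an integer for every large $n$ prime to $p$. Applying this to the coprime integers $n$ and $n+p$ gives $\mathrm{Sw}_KV\in\mathbb Z$. ∎
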